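\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ric}{\operatorname{Ric}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{A Bernstein theorem and Morse index estimates\\
for Yang--Mills fields in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a Yang--Mills connection on $\R^3$ with compact semisimple
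structure group and curvature $F$. We prove that $A$ is either flat or
unstable. No assumption is made on the energy, on the growth of $F$, or
on symmetry. In the unstable case, the Morse index in a ball grows at
least linearly with the radius, and the bottom of the spectrum of the
second variation is comparable to $-\sup|F|$. On a closed three-manifold
we show that $1+\ind(A)$ is comparable to $1+\int|F|^{3/2}$, and that
$\sup|F|\le C(1+\ind(A))^2$. In particular, Yang--Mills connections of
bounded index form a compact set modulo gauge transformations.
\\[2mm]
\noindent 2020 {\em Mathematics Subject Classification.}
Primary 58E15; Secondary 53C07, 35B35, 35B45, 35B53.\\[1mm]
\noindent {\em Keywords.} Curvature estimate, Morse index, stability,
Yang--Mills connection.
\end{abstract}

\section{Introduction}

Let $G$ be a compact Lie group whose Lie algebra $\g$ is semisimple, and
fix an invariant inner product on $\g$. Let $(M,g)$ be a Riemannian
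three-manifold of {\em bounded geometry}: it is complete, its injectivity
radius is positive, and its curvature tensor is bounded together with each
of its covariant derivatives. The main examples are $\R^3$ and closed
manifolds. We write $B(x,r)$ for the open geodesic ball.

Let $A$ be a smooth connection on a principal $G$-bundle $P$ over an open
subset of $M$, with covariant derivative $\nabla$ and curvature $F=F_A$.
In an orthonormal frame, $|F|^2=\sum_{i<j}|F_{ij}|^2$. We always assume
that $A$ is a {\em Yang--Mills connection}, that is, $d_A^*F=0$. The
second variation of the energy $\frac12\int|F|^2$ at $A$ is the quadratic
form
\begin{equation}\label{Q}
Q[a]:=\int\left(|d_Aa|^2+\mathcal F(a)\right),\qquad
\mathcal F(a):=\sum_{i,j}\langle[F_{ij},a_i],a_j\rangle .
\end{equation}
Here $a$ is a {\em test form}, that is, a smooth compactly supported
one-form with values in $\ad P$.

\begin{definition}
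The {\em Morse index} $\ind(A,U)$ of $A$ in an open set $U$ is the
supremum of the dimensions of the spaces of test forms supported in $U$
on which $Q$ is negative definite. The connection is {\em stable} in $U$
if $\ind(A,U)=0$. If $A$ is defined on all of $M$, we put
\[
\ind(A):=\ind(A,M),\qquad
\lambda_0(A):=\inf_{a\neq0}\frac{Q[a]}{\int|a|^2}\,.
\]
\end{definition}

Flat connections are stable. The Bernstein problem asks whether $\R^3$
carries any other stable Yang--Mills connection. Several nearby situations
do admit such connections. For the group $U(1)$, which we have excluded,
the energy is convex and every solution is stable. On $\R^4$ the
instantons are stable. There are also stable nonflat $SU(2)$ connections
on suitable flat three-tori (Remark~\ref{torus}). Our first result shows
that on $\R^3$ there are none.

\begin{theorem}\label{main}
Every stable Yang--Mills connection on $\R^3$ is flat. More precisely,
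there are constants $c,C>0$, depending only on $G$ and its inner product,
such that every Yang--Mills connection $A$ on $\R^3$ satisfies
\begin{equation}\label{linear}
\ind(A,B(x,R))\ge cR\,|F(x)|^{1/2}-1\qquad\forall x\in\R^3,\ R>0,
\end{equation}
and
\begin{equation}\label{rate}
-C\sup|F|\le\lambda_0(A)\le-c\sup|F| ,
\end{equation}
where the value $\sup|F|=\infty$ is allowed.
\end{theorem}

Theorem~\ref{main} is the gauge-theoretic counterpart of the theorem that
complete two-sided stable minimal surfaces in $\R^3$ are planes
\cite{dCP,FCS}. It also answers a question that comes from physics: can a
smooth, source-free, static, purely magnetic Yang--Mills field be
classically stable? Nielsen and Olesen \cite{NO} found that a constant
field has an unstable mode, and this led to the study of inhomogeneous
configurations, such as the vortex lattices of \cite{AO}. By
\eqref{rate}, every nonflat classical solution is unstable, with the same
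dependence on the field strength as in the constant case.

The earlier general results known to us require control of the energy.
A scaling argument shows that Yang--Mills fields of finite energy on
$\R^3$ are flat \cite{JT}, and energy $o(R)$ in $B(0,R)$ is enough
(see \cite{KW} and Lemma~\ref{mono}). So the problem concerns only fields
of infinite energy. The rigidity theorems for stable or minimizing fields
of Bourguignon, Lawson and Simons (see \cite{BL}) and of Stern \cite{St}
deal with compact manifolds or with square integrable curvature.

Our second result is a local estimate. For a stable connection it is the
analogue of Schoen's curvature estimate \cite{Sch} for minimal surfaces.

\begin{theorem}\label{local}
There are constants $r_0,C>0$, depending only on $M$, $G$ and the inner
product, with the following property. If $r\le r_0$ and $A$ is a
Yang--Mills connection in a neighborhood of $\overline{B(x,r)}$, then
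\begin{equation}\label{localest}
r\,|F(x)|^{1/2}+\int_{B(x,r/2)}|F|^{3/2}
\le C\bigl(1+\ind(A,B(x,r))\bigr).
\end{equation}
If $M=\R^3$, then \eqref{localest} holds for all $r>0$.
\end{theorem}

Upper bounds for the index in terms of the curvature follow from the
Cwikel--Lieb--Rozenblum inequality; see \cite{BB}, and \cite{GKS} for
dimension four. Lower bounds in terms of the topological charge were
proved by Taubes \cite{Ta} for nonminimal Yang--Mills fields on $S^4$ and
for nonminimal finite energy Yang--Mills--Higgs fields on $\R^3$.
Theorem~\ref{local} shows that in dimension three the
Cwikel--Lieb--Rozenblum bound can be reversed. It also shows that a bound
on the index alone gives compactness, as in the theorem of Bahri and Lions
\cite{BaL} on superlinear scalar equations.

\begin{corollary}\label{closed}
Let $M$ be closed. There is a constant $C$ such that every Yang--Mills
connection on every principal $G$-bundle over $M$ satisfies
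\begin{gather}
C^{-1}\bigl(1+\ind(A)\bigr)\le1+\int_M|F|^{3/2}
\le C\bigl(1+\ind(A)\bigr),\label{twosided}\\
\sup_M|F|\le C\bigl(1+\ind(A)\bigr)^2 .\label{supbound}
\end{gather}
For each bundle $P$ and each $N$, the Yang--Mills connections on $P$ of
index at most $N$ form a $C^\infty$-compact set modulo gauge
transformations, and the energy takes only finitely many values on this
set.
\end{corollary}

\section{Preliminary results}

The letters $c$ and $C$ denote positive constants that may change from
line to line. Along with $Q$ we use the gauge fixed form
\[
\widetilde Q[a]:=Q[a]+\int|d_A^*a|^2\ \ge\ Q[a].
\]
The Weitzenb\"ock formula \cite{BL} reads
\begin{equation}\label{weitz}
\int\left(|d_Aa|^2+|d_A^*a|^2\right)
=\int\left(|\nabla a|^2+\Ric(a,a)+\mathcal F(a)\right),
\end{equation}
and therefore
\begin{equation}\label{Qtilde}
\widetilde Q[a]=\int\left(|\nabla a|^2+\Ric(a,a)+2\mathcal F(a)\right).
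\end{equation}
In dimension three, $\beta:=*F$ is a one-form, defined up to the choice of
a local orientation. By the Yang--Mills equation and the Bianchi identity,
\begin{equation}\label{harm}
d_A\beta=0,\qquad d_A^*\beta=0 .
\end{equation}
Our first lemma tests stability with $\beta$. The use of test forms built
from the curvature goes back to \cite{BL}; see also \cite{St}.

\begin{lemma}\label{cacc}
If $A$ is stable on $\R^3$, then
\begin{equation}\label{cacceq}
\int\eta^2|\nabla F|^2\le6\int|F|^2|\nabla\eta|^2
\qquad\forall\eta\in C_0^\infty(\R^3).
\end{equation}
\end{lemma}

\begin{proof}
Let $a=\eta\beta$ and $H=\int|F|^2|\nabla\eta|^2$. By \eqref{harm}, the
left side of \eqref{weitz} equals $H$. Hence
$\int\mathcal F(a)=H-\int|\nabla a|^2$, and
\[
0\le\widetilde Q[a]=2H-\int|\nabla a|^2 .
\]
Since $\eta\nabla\beta=\nabla a-d\eta\otimes\beta$, we obtain
$\|\eta\nabla\beta\|_{L^2}\le(\sqrt2+1)\sqrt H$.
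\end{proof}

Inequality \eqref{cacceq} says nothing when $F$ is parallel. That case is
covered by the Nielsen--Olesen instability \cite{NO}, whose proof we
include. This is the only place where semisimplicity is used.

\begin{lemma}\label{NOlem}
If $A$ is stable on $\R^3$ and $\nabla F=0$, then $F=0$.
\end{lemma}

\begin{proof}
In the radial gauge centered at the origin, the components $F_{ij}$ are
constant and $A_j=\frac12\sum_ix_iF_{ij}$. Moreover,
$[F_{kl},F_{ij}]=[\nabla_k,\nabla_l]F_{ij}=0$. So the operators
$\ad F_{ij}$ are skew-symmetric and commute.

Suppose that $F\ne0$. Since $\g$ has trivial center, these operators do
not all vanish. Hence they have a common invariant plane, which we
identify isometrically with $\C$, on which $\ad F_{jk}$ is multiplication
by $\mathrm if_{jk}$, with $f$ a nonzero real two-form. After a rotation
of $\R^3$ we have $f=b\,dx_1\wedge dx_2$ with $b>0$.

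For a real function $w\in C_0^\infty(\R^3)$, consider the test form
$a=w\,dx_1-\mathrm iw\,dx_2$ with values in this plane. Put
$s^2=x_1^2+x_2^2$. Then
\[
\mathcal F(a)=-2bw^2,\qquad
|\nabla a|^2=2|\nabla w|^2+\tfrac12b^2s^2w^2 .
\]
The function $\varphi=e^{-bs^2/4}$ satisfies
$-\Delta\varphi+\frac14b^2s^2\varphi=b\varphi$. The ground state
substitution $w=\varphi\chi$ (see e.g. \cite{PT}) turns \eqref{Qtilde}
into
\[
\widetilde Q[a]=2\int\varphi^2\left(|\nabla\chi|^2-b\chi^2\right).
\]
Take $\chi(x)=\chi_0(x/k)$, where $\chi_0\in C_0^\infty(\R^3)$ equals $1$
on $B(0,1)$. As $k\to\infty$, we have
$\int\varphi^2|\nabla\chi|^2=O(1/k)$ and $\int\varphi^2\chi^2\to\infty$.
Thus $Q[a]\le\widetilde Q[a]<0$ for large $k$, a contradiction.
\end{proof}

We now fix the radius $r_0\in(0,1]$. We require that $4r_0$ be smaller
than the injectivity radius, and that the volumes of geodesic balls and
spheres of radius at most $4r_0$ be within a factor $2$ of their Euclidean
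values. One more smallness condition appears in the next lemma, which is
the monotonicity formula for harmonic one-forms (cf. \cite{KW}).

\begin{lemma}\label{mono}
Let $A$ be defined near $\overline{B(y,s)}$, where $s\le r_0$, and put
$E(\sigma)=\int_{B(y,\sigma)}|F|^2$. If $r_0$ is small enough, depending
only on $M$, then
\begin{equation}\label{monoeq}
E(s)\le2s\int_{\partial B(y,s)}|F|^2,\qquad
\frac{E(\sigma)}\sigma\le2\,\frac{E(s)}s\quad(0<\sigma\le s).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{harm}, the symmetric tensor
$S_{ij}=\frac12|\beta|^2g_{ij}-\langle\beta_i,\beta_j\rangle$ is
divergence free. Its trace is $\frac12|F|^2$, and
$S(\nu,\nu)\le\frac12|F|^2$ for every unit vector $\nu$. The gradient $X$
of $\frac12\dist(y,\cdot)^2$ satisfies $\nabla X=g+O(\sigma^2)$ in
$B(y,\sigma)$. Applying the divergence theorem to $S(X,\cdot)$, we get
\[
(1-C_0\sigma^2)E(\sigma)\le\sigma E'(\sigma),
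\]
with $C_0=C_0(M)$. So $e^{C_0\sigma^2/2}E(\sigma)/\sigma$ is
nondecreasing. Both claims follow if $C_0r_0^2\le\frac12$.
\end{proof}

The last two lemmas of this section describe the standard blow-up
procedure.

\begin{lemma}\label{pick}
Let $A$ be defined near $\overline{B(x,r)}$, and let $F(x)\ne0$. There is
a ball $B(y,d)\subset B(x,r)$ with $d\le r/2$ such that
$\rho:=|F(y)|^{-1/2}$ satisfies
\begin{equation}\label{pickeq}
\rho\le|F(x)|^{-1/2},\qquad
\frac d\rho\ge\frac r2\,|F(x)|^{1/2},\qquad
|F|\le4\rho^{-2}\ \text{ in }B(y,d).
\end{equation}
\end{lemma}

\begin{proof}
Let $y$ maximize $h(z)=(r-\dist(x,z))^2|F(z)|$ over $\overline{B(x,r)}$,
and put $2d=r-\dist(x,y)$. Then $4d^2\rho^{-2}=h(y)\ge r^2|F(x)|$, which
gives the first two inequalities. For $z\in B(y,d)$ we have
$d^2|F(z)|\le h(z)\le h(y)$, which gives the third.
\end{proof}

\begin{lemma}\label{blow}
Let $A_k$ be Yang--Mills connections near $\overline{B(x_k,r_k)}$ with
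$r_k^2|F_{A_k}(x_k)|\to\infty$. Assume that $r_k\le r_0$ or that $M=\R^3$.
Let $y_k,d_k,\rho_k$ be given by Lemma~\ref{pick}, and let $A_k'$ be the
pullback of $A_k$ to $B(0,d_k/\rho_k)\subset\R^3$ under the map
$z\mapsto\exp_{y_k}(\rho_kz)$.

After gauge transformations, a subsequence of $\{A_k'\}$ converges in
$C^\infty_{loc}(\R^3)$ to a Yang--Mills connection $A_\infty$ on $\R^3$
with $|F_{A_\infty}|\le4$ and $|F_{A_\infty}(0)|=1$.

If in addition $Q_{A_k}[a]\ge-\varepsilon_k\rho_k^{-2}\int|a|^2$ for all
test forms supported in $B(x_k,r_k)$, where $\varepsilon_k\to0$, then
$A_\infty$ is stable.
\end{lemma}

\begin{proof}
By \eqref{pickeq}, $d_k/\rho_k\to\infty$. In particular, $\rho_k\to0$ if
$r_k\le r_0$. In either case the pullbacks $g_k$ of $\rho_k^{-2}g$
converge to the Euclidean metric in $C^\infty_{loc}$. With respect to
$g_k$, the connection $A_k'$ is Yang--Mills, and its curvature has norm at
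most $4$ everywhere and norm $1$ at the origin.

Uhlenbeck's compactness theorem \cite{Uh,We} states that Yang--Mills
connections with uniformly bounded curvature, for smoothly converging
metrics, subconverge smoothly on compact sets modulo gauge
transformations. This gives $A_\infty$.

The additional hypothesis is gauge invariant, and after rescaling it reads
$Q_{A_k'}[a]\ge-\varepsilon_k\int|a|^2$. For a fixed test form $a$ we may
let $k\to\infty$, and we obtain $Q_{A_\infty}[a]\ge0$.
\end{proof}

\section{Stable connections and the curvature estimate}

To conclude from \eqref{cacceq} that $\nabla F=0$, we need cutoff
functions $\eta_R\to1$ with $\int|F|^2|\nabla\eta_R|^2\to0$. Boundedness
of $F$ gives only $O(R)$ for this integral. The improvement comes from the
following lemma: wherever a stable field is strong, it must vary on its
own length scale.

\begin{lemma}\label{gap}
There is a constant $K$ such that for every stable Yang--Mills connection
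on $\R^3$, every $x\in\R^3$, and every $0<t\le|F(x)|$,
\begin{equation}\label{gapeq}
\int_{B(x,Kt^{-1/2})}|\nabla F|^2\ge K^{-1}t^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that for each $k\in\mathbb N$ the inequality with $K=k$ fails for
some $A_k,x_k,t_k$. Apply Lemma~\ref{blow} with $r_k=kt_k^{-1/2}$. Since
$\rho_k\le t_k^{-1/2}$,
\[
\int_{B(0,d_k/\rho_k)}|\nabla F_{A_k'}|^2
=\rho_k^3\int_{B(y_k,d_k)}|\nabla F_{A_k}|^2
\le\frac{\rho_k^3\,t_k^{3/2}}k\le\frac1k\,.
\]
So $A_\infty$ is stable, and its curvature is parallel and nonzero. This
contradicts Lemma~\ref{NOlem}.
\end{proof}

\begin{proposition}\label{bounded}
A stable Yang--Mills connection on $\R^3$ with $|F|\le4$ is flat.
\end{proposition}

\begin{proof}
Let $\eta_R\in C_0^\infty(B(0,2R))$ be equal to $1$ on $B(0,R)$, with
$|\nabla\eta_R|\le2/R$. Lemma~\ref{cacc} with $\eta=\eta_{3R}$ gives
\begin{equation}\label{first}
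\int_{B(0,3R)}|\nabla F|^2\le CR .
\end{equation}

Put $\tau=R^{-2/3}$ and $\Omega_t=\{x\in B(0,2R):|F(x)|\ge t\}$. Let $R$
be so large that $K\tau^{-1/2}\le R$. For $t\ge\tau$, set $s=Kt^{-1/2}$,
and choose a maximal family of points $x_1,\dots,x_N\in\Omega_t$ with
mutual distances at least $2s$. The balls $B(x_i,s)$ are disjoint and lie
in $B(0,3R)$. By \eqref{gapeq} and \eqref{first}, $N\le CRt^{-3/2}$. The
balls $B(x_i,2s)$ cover $\Omega_t$, and so
\[
|\Omega_t|\le CNs^3\le CRt^{-3}\qquad\forall t\ge\tau .
\]
Consequently,
\[
\int_{B(0,2R)}|F|^2=\int_0^\infty2t\,|\Omega_t|\,dt
\le C\tau^2R^3+\frac{CR}\tau\le CR^{5/3}.
\]
Thus $\int|F|^2|\nabla\eta_R|^2\le CR^{-1/3}\to0$ as $R\to\infty$. By
Lemma~\ref{cacc}, $\nabla F=0$, and by Lemma~\ref{NOlem}, $F=0$.
\end{proof}

\begin{proposition}\label{curv}
There is a constant $C_1$ such that if $r\le r_0$, and $A$ is defined near
$\overline{B(x,r)}$ and stable in $B(x,r)$, then $|F(x)|\le C_1r^{-2}$.
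\end{proposition}

\begin{proof}
Otherwise there are $A_k,x_k,r_k$ as in the statement with
$r_k^2|F_{A_k}(x_k)|\to\infty$. Lemma~\ref{blow} then produces a stable
nonflat connection on $\R^3$ with $|F|\le4$, contrary to
Proposition~\ref{bounded}.
\end{proof}

\section{Bounding the curvature by the Morse index}

We first observe that stability in a shell controls the curvature in the
whole ball that it encloses.

\begin{lemma}\label{shell}
There is a constant $C_2$ such that if $2R\le r_0$, and $A$ is defined
near $\overline{B(y,2R)}$ and stable in
$B(y,2R)\setminus\overline{B(y,R)}$, then
$\int_{B(y,R)}|F|^{3/2}\le C_2$.
\end{lemma}

\begin{proof}
By Proposition~\ref{curv}, $|F|\le4C_1R^{-2}$ on $\partial B(y,3R/2)$.
The first inequality in \eqref{monoeq} gives
$\int_{B(y,3R/2)}|F|^2\le C/R$. By H\"older's inequality,
\[
\int_{B(y,R)}|F|^{3/2}\le(C/R)^{3/4}(CR^3)^{1/4}\le C_2 . \qedhere
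\]
\end{proof}

To find many disjoint unstable shells we use a theorem of Grigor'yan,
Netrusov and Yau, who applied it in a similar way to the index of minimal
surfaces. For an annulus $\mathcal A=\{z\in X:s\le\dist(y,z)<R\}$ in a
metric space $X$, where $0\le s<R$, put
$2\mathcal A=\{z\in X:s/2\le\dist(y,z)<2R\}$.

\begin{theorem}[\cite{GNY}]\label{GNYthm}
Let $X$ be a compact metric space in which every ball can be covered by
$N$ balls of half the radius, and let $\mu$ be a finite nonatomic Borel
measure on $X$. For every $k\in\mathbb N$ there are annuli
$\mathcal A_1,\dots,\mathcal A_k$ such that the sets $2\mathcal A_i$ are
disjoint and $\mu(\mathcal A_i)\ge c_0\,\mu(X)/k$. The constant $c_0>0$
depends only on $N$.
\end{theorem}

\begin{proof}[{\bf Proof of Theorem~\ref{local}}]
Let $r\le r_0$. We begin with the integral in \eqref{localest}. Let
$X=\overline{B(x,r)}$, with the distance of $M$, and let $\mu$ be the
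measure with density $|F|^{3/2}$ on $B(x,r/2)$ and zero elsewhere. By our
choice of $r_0$, the covering number $N$ of $X$ is bounded by an absolute
constant.

Let $k$ be the integer part of $c_0\mu(X)/(2C_2)$. It suffices to show
that $k\le\ind(A,B(x,r))+C$, and we may assume that $k\ge1$.
Theorem~\ref{GNYthm} gives annuli $\mathcal A_i$, with centers $y_i$ and
radii $s_i<R_i$, such that $\mu(\mathcal A_i)\ge2C_2$. In particular, each
$\mathcal A_i$ meets $B(x,r/2)$.

We claim that $R_i>r/8$ for at most $C$ values of $i$. For such an $i$
there is a point $p\in\mathcal A_i\cap B(x,5r/8)$ with
$\dist(p,y_i)\ge r/16$. Indeed, take any
$p\in\mathcal A_i\cap B(x,r/2)$. If $\dist(p,y_i)<r/16$, then
$s_i<r/16<R_i$ and $y_i\in B(x,9r/16)$, so we may replace $p$ by any point
at distance $r/16$ from $y_i$. It follows that
$B(p,r/32)\subset2\mathcal A_i$. These balls are disjoint and lie in $X$,
and comparing volumes proves the claim.

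For each of the remaining indices, $B(y_i,2R_i)\subset B(x,7r/8)$, and
\[
\int_{B(y_i,R_i)}|F|^{3/2}\ge\mu(\mathcal A_i)>C_2 .
\]
By Lemma~\ref{shell}, there is a test form $a_i$ with $Q[a_i]<0$ supported
in $B(y_i,2R_i)\setminus\overline{B(y_i,R_i)}\subset2\mathcal A_i$. The
supports are disjoint, so $Q$ is negative definite on the span of the
$a_i$. Hence $\ind(A,B(x,r))\ge k-C$, and
\begin{equation}\label{integral}
\int_{B(x,r/2)}|F|^{3/2}\le C\bigl(1+\ind(A,B(x,r))\bigr).
\end{equation}

We turn to the pointwise term, and assume that $F(x)\neq0$. Apply
Lemma~\ref{pick} in the ball $B(x,r/2)$. Since $r|F(x)|^{1/2}\le4d/\rho$,
there is nothing to prove if $d\le\rho$. Suppose that $\rho<d$. By the
Bochner formula for $\beta$ and \eqref{pickeq},
\[
\Delta|F|^2\ge-C(1+|F|)|F|^2\ge-C\rho^{-2}|F|^2\quad\text{in }B(y,\rho).
\]
The mean value inequality for subsolutions therefore gives
\[
\int_{B(y,\rho)}|F|^2\ge c\rho^3|F(y)|^2=\frac c\rho\,.
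\]
By the second inequality in \eqref{monoeq},
$\int_{B(y,d)}|F|^2\ge cd/\rho^2$. Since $|F|^{1/2}\le2/\rho$ in $B(y,d)$,
\[
\int_{B(x,r/2)}|F|^{3/2}\ge\frac\rho2\int_{B(y,d)}|F|^2
\ge\frac{cd}{2\rho}\ge\frac c8\,r\,|F(x)|^{1/2}.
\]
Together with \eqref{integral}, this proves \eqref{localest}.

On $\R^3$, each term of \eqref{localest} is invariant under dilations, so
the restriction $r\le r_0$ can be dropped.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{main}}]
Inequality \eqref{linear} is contained in Theorem~\ref{local}. Letting
$R\to\infty$, we see that a connection of finite index on $\R^3$ is flat.
In particular, a stable connection is flat.

The lower bound in \eqref{rate} follows from
$|\mathcal F(a)|\le C|F||a|^2$. If $A$ is flat, then $\lambda_0(A)=0$,
since $Q$ vanishes on the forms $d_A\chi$. It remains to find $c>0$ such
that $\lambda_0(A)\le-c|F(x)|$ whenever $F(x)\ne0$.

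If there is no such $c$, then there are $A_k$ and $x_k$ with
$t_k:=|F_{A_k}(x_k)|>0$ and $\lambda_0(A_k)>-t_k/k$. Apply
Lemma~\ref{blow} with $r_k=kt_k^{-1/2}$. Since $t_k\le\rho_k^{-2}$, its
additional hypothesis holds with $\varepsilon_k=1/k$. So $A_\infty$ is
stable and nonflat, a contradiction.
\end{proof}

\section{Yang--Mills connections on closed three-manifolds}

Let $M$ be closed. Since $A$ is a critical point of a gauge invariant
functional, $Q[a+d_A\chi]=Q[a]$ for every section $\chi$ of $\ad P$. Every
test form decomposes as $a=a'+d_A\chi$ with $d_A^*a'=0$, where $a'$
depends linearly on $a$, and then $Q[a]=\widetilde Q[a']$. Since also
$Q\le\widetilde Q$, the forms $Q$ and $\widetilde Q$ have the same index.

We use two known results.

\smallskip
\noindent(i) {\em The covariant Cwikel--Lieb--Rozenblum inequality}
\cite{BB,RS}. Let $\nabla$ be a metric connection on a vector bundle of
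rank $\ell$ over $M$, and let $V\ge0$ be a bounded function. The number of
negative eigenvalues of $\nabla^*\nabla+1-V$ is at most
$C(M)\,\ell\int_MV^{3/2}$.

\smallskip
\noindent(ii) {\em R\aa de's gradient inequality} \cite{Ra}, of which we
need only the following consequence. Every Yang--Mills connection on $M$
has an $H^1$-neighborhood in which all Yang--Mills connections have the
same energy.

\begin{proof}[{\bf Proof of Corollary~\ref{closed}}]
Apply Theorem~\ref{local} with $r=r_0$, and note that
$\ind(A,B(x,r_0))\le\ind(A)$. This gives \eqref{supbound}. Covering $M$ by
finitely many balls of radius $r_0/2$, we also obtain the second
inequality in \eqref{twosided}.

The first inequality in \eqref{twosided} is the known one. By
\eqref{Qtilde},
\[
\widetilde Q[a]\ge\int\left(|\nabla a|^2+|a|^2-V|a|^2\right),
\qquad V=C(1+|F|),
\]
and we apply (i).

By \eqref{supbound} and Uhlenbeck's theorem, every sequence of Yang--Mills
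connections on $P$ of index at most $N$ has a subsequence that converges
smoothly modulo gauge transformations. The limit has index at most $N$,
because negative definiteness of $Q$ on a fixed finite-dimensional space
is an open condition. This proves compactness. By (ii), the energy is
locally constant on this compact set, so it takes finitely many values.
\end{proof}

\begin{remark}\label{torus}
The term $1$ on the right side of \eqref{twosided} and \eqref{supbound}
cannot be omitted, even for flat $M$. The example is a field of constant
curvature, of the kind studied in \cite{vB}. Let
$M=(\R/L\Z)^2\times(\R/2\pi\Z)$, where $b:=4\pi/L^2\le\frac14$. Take the
$SU(2)$ connection induced on $\mathcal L\oplus\mathcal L^{-1}$ by a line
bundle $\mathcal L$ such that $\mathcal L^2$ has curvature
$\mathrm ib\,dx_1\wedge dx_2$ and holonomy $-1$ along the third circle.
The adjoint bundle is $\R\oplus\mathcal L^2$. On the first summand,
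$\mathcal F=0$. On the second, $\nabla^*\nabla\ge b+\frac14$ and
$\mathcal F(a)\ge-b|a|^2$. By \eqref{Qtilde}, $\widetilde Q\ge0$, so this
nonflat connection is stable. In accordance with Theorem~\ref{main}, its
lift to $\R^3$ is unstable.
\end{remark}

\end{document}
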